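\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\SSS}{{\mathbb S}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fs}{{\mathfrak s}}

\begin{document}

\title[Four-dimensional Poisson $b$-manifolds]{Four-dimensional Poisson $b$-manifolds and achiral Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine which closed four-manifolds are Poisson $b$-manifolds (log-symplectic manifolds) with nonempty critical hypersurface. An orientable four-manifold admits such a structure if and only if its intersection form is indefinite. A non-orientable one does if and only if $b_2>0$ and $w_2$ has an integral lift.

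The main step is that every closed oriented indefinite four-manifold is an achiral Lefschetz fibration over the sphere with homologically essential fiber. No stabilization of the manifold and no fold singularities are needed.
\end{abstract}
\maketitle

\section{Introduction}

A Poisson $b$-manifold is a Poisson manifold $(X^{2n},\Pi)$ on which $\Pi^n$ vanishes transversally. It is symplectic away from a hypersurface $Z$. Guillemin, Miranda and Pires \cite{GMP1,GMP2} showed that $Z$ is cosymplectic, and that every compact cosymplectic manifold arises in this way from a germ of Poisson $b$-manifold. The corresponding global problem is to decide which closed manifolds carry such a structure with $Z\neq\emptyset$.

In this paper we solve that problem in dimension four. \emph{A closed connected four-manifold $X$ is a Poisson $b$-manifold with $Z\neq\emptyset$ if and only if either $X$ is orientable and its intersection form is indefinite, or $X$ is non-orientable, $b_2(X)>0$ and $w_2(X)$ has an integral lift.} In contrast with the symplectic case, the answer does not depend on the smooth structure.

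In Section \ref{obstructions} we recall why these conditions are necessary. The first obstruction comes from the cosymplectic structure on $Z$ and the second from the $b$-tangent bundle.

In Section \ref{pencils} we study achiral Lefschetz pencils on manifolds with concave boundary. We show that a neighbourhood of a surface with nonzero self-intersection carries pencils with arbitrarily many base points, all inducing the same open book on the boundary. We then show that two base points of opposite signs can be traded for any stabilization of the boundary open book, without changing the manifold.

In Section \ref{oriented} we combine these facts to prove that every indefinite four-manifold is an achiral Lefschetz fibration over $\SSS^2$ with essential fiber (Theorem \ref{thm:oriented}). In Section \ref{nonorientable} we prove an equivariant version on the orientation cover of a non-orientable manifold. In Section \ref{poisson} we deduce the classification (Theorem \ref{thm:main}). In the orientable case we can also prescribe the cohomology class of the form and take $Z$ to be connected.

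The obstructions are due to M\u{a}rcu\c{t} and Osorno Torres \cite{MO}, Cavalcanti \cite{C} and Klaasse \cite{K}. Compact orientable $b$-surfaces were classified by Radko \cite{R}, and existence on open manifolds was studied in \cite{FMM}. The passage from achiral fibrations to Poisson structures is due to Cavalcanti \cite{C} and Cavalcanti--Klaasse \cite{CK}. Cavalcanti settled the case of the manifolds $\#m\CP^2\#n\overline{\CP}{}^2$. He also showed that a simply connected four-manifold becomes a Poisson $b$-manifold after connected sum with an $\SSS^2$-bundle over $\SSS^2$.

The results closest to Theorem \ref{thm:oriented} are those of Etnyre and Fuller \cite{EF} and of Gay and Kirby \cite{GK}. The former obtain an achiral fibration on any closed oriented four-manifold after surgery on a circle. The latter keep the manifold fixed but allow circles of fold singularities; see also \cite{AKar,B,L}. We take from \cite{EF,GK} the strategy of splitting the manifold in two and matching open books by the theorem of Giroux and Goodman. The difficulty in that strategy is to stabilize the concave piece, and it is there that folds appear in \cite{GK}. Our contribution is to use base points in their place. The way we produce base points is a variant of degree doubling \cite{S,AK}, and Matsumoto's torus fibration of $\SSS^4$ \cite{M} can be seen as the simplest case of the way we remove them. We make no claim about dimensions greater than four.

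\section{Introducing two obstructions}\label{obstructions}

\subsection{The critical hypersurface and the first obstruction}

Throughout, $X$ is a closed connected smooth four-manifold, not necessarily orientable.

\begin{definition}
A Poisson manifold $(X,\Pi)$ is a \textbf{Poisson $b$-manifold} if $\Pi\wedge\Pi$ is transverse to the zero section of $\Lambda^4TX$. Its zero set $Z$ is the \textbf{critical hypersurface}.
\end{definition}

Let ${}^bTX$ be the bundle whose sections are the vector fields tangent to $Z$. Giving $\Pi$ is the same as giving its inverse $\omega$, a closed nondegenerate two-form on ${}^bTX$, called a \textbf{$b$-symplectic form}. On a tubular neighbourhood of $Z$,
$$\omega=d\log|t|\wedge\alpha+\beta .$$
Here $|t|$ is a fiber norm, and $\alpha$ and $\beta$ are closed forms pulled back from $Z$ such that $\alpha\wedge\beta$ is a volume form on $Z$ \cite{GMP2,MO}. Let $\lambda$ be a function that equals $|t|$ near $Z$, is smooth and positive off $Z$, and equals $1$ outside the neighbourhood. Then $\omega-d\log\lambda\wedge\alpha$ is a smooth closed form. We call its class $a\in H^2(X;\RR)$ the \textbf{class of $\omega$}.

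\begin{proposition}[\cite{MO,C}]\label{first}
If $Z\neq\emptyset$, then $b_2(X)>0$. If moreover $X$ is orientable, then its intersection form is indefinite.
\end{proposition}

\begin{proof}
Approximate $\alpha$ by a closed form with rational periods. It defines a fibration $Z\to\SSS^1$, and $\beta$ is an area form on its fiber $F$. Hence $\langle a,F\rangle\neq0$. If $X$ is orientable, then $F$ has trivial normal bundle, so $[F]$ is a non-torsion class of square zero.
\end{proof}

\subsection{The $b$-tangent bundle and the second obstruction}

The next condition holds automatically when $X$ is orientable.

\begin{proposition}[cf.\ \cite{K}]\label{second}
If $X$ is a Poisson $b$-manifold, then $w_2(X)$ has an integral lift.
\end{proposition}

\begin{proof}
Let $\ell=\Lambda^4TX$, with a metric. It has a section $s$ vanishing transversally along $Z$. Near $Z$ we can write ${}^bTX=V\oplus\RR$ and $TX=V\oplus\ell$ in such a way that the anchor ${}^bTX\to TX$ is $\mathrm{id}\oplus s$. If $\chi$ is a cutoff function equal to $1$ on $Z$, the map
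$$\begin{pmatrix}s&\chi\\-\chi&s^*\end{pmatrix}:\RR\oplus\ell\longrightarrow\ell\oplus\RR$$
is invertible. Extending it by the anchor and $s^*$ gives an isomorphism ${}^bTX\oplus\ell\cong TX\oplus\RR$. Since ${}^bTX$ is a complex bundle, $w_2(X)$ is the reduction of $c_1({}^bTX)$.
\end{proof}

\section{Achiral pencils and open books}\label{pencils}

\subsection{Open books and their fillings}

We identify $\SSS^2$ with $\CP^1=\CC\cup\{\infty\}$. We write $D=\{|w|\le\delta\}$ for a small disc around $0$, which we shrink when convenient.

\begin{definition}
An \textbf{achiral pencil} on a compact oriented four-manifold $V$ is a smooth map $f:V\setminus B\to\SSS^2$, where $B$ is a finite set of interior points, such that:
\begin{enumerate}
\item near each point of $B$, called a \textbf{base point}, $f=[z_1:z_2]$ in some complex chart;
\item the critical points are interior and have distinct values, and near each of them $f=z_1z_2$ in some complex charts.
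\end{enumerate}
A base point or a critical point is \textbf{positive} if the chart on $V$ preserves the orientation, and \textbf{negative} otherwise. If $B=\emptyset$ we call $f$ an \textbf{achiral Lefschetz fibration}.
\end{definition}

The fibers are the closures of the level sets, oriented by the orientations of $V$ and $\SSS^2$. Away from finitely many points, the splitting $TV\cong\ker df\oplus f^*T\SSS^2$ defines an almost complex structure. Its spin$^c$ structure extends uniquely to a spin$^c$ structure $\fs_f$ on $V$.

An \textbf{open book} $\cO=(P,\phi)$ on a closed oriented three-manifold $Y$ is a decomposition $Y=P_\phi\cup(\partial P\times D)$. Here $P_\phi$ is the mapping torus, over $\partial D$, of a diffeomorphism $\phi$ of the page $P$ which is the identity near $\partial P$. The two projections define a map $Y\to D$. An open book supports a contact structure, and we denote the spin$^c$ structure of this plane field by $\fs(\cO)$. We refer to \cite{E} for the standard facts on open books.

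To \textbf{stabilize} $\cO$ along a properly embedded arc $\gamma\subset P$, attach a band $h$ to $P$ at the ends of $\gamma$, close $\gamma$ to a curve $c$ along the core of $h$, and compose $\phi$ with a Dehn twist $\tau_c^{\pm1}$. We allow both signs. The new three-manifold is identified with $Y$ by a diffeomorphism which is the identity outside a ball around $\gamma$. By Cerf's theorem this determines it up to isotopy.

\begin{theorem}[Giroux--Goodman \cite{GG}]\label{GG}
Two open books $\cO$ and $\cO'$ on a closed connected oriented three-manifold become isotopic after finitely many stabilizations of each if and only if $\fs(\cO)=\fs(\cO')$.
\end{theorem}

\begin{definition}
A \textbf{filling} is an achiral Lefschetz fibration $W\to D$ whose fiber $P$ is connected with nonempty boundary, and whose vanishing cycles are nonzero in $H_1(P)$.
\end{definition}

A filling $f$ induces an open book $\cO$ on $\partial W$. The complex tangencies along $\partial W$ are homotopic to the supported plane field, so $\fs(\cO)=\fs_f|_{\partial W}$. Every stabilization of $\cO$ is induced by another filling on the same manifold $W$: attach the one-handle $h\times D$ and cancel it by a Lefschetz two-handle along $c$.

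A \textbf{two-handlebody} is a compact connected oriented four-manifold built from handles of index at most two. The following is a theorem of Harer \cite{H}, with the control of the plane field introduced in \cite{EF}.

\begin{lemma}\label{harer}
Let $\fs$ be a spin$^c$ structure on a two-handlebody $W$. Then $W$ carries a filling whose open book $\cO$ satisfies $\fs(\cO)=\fs|_{\partial W}$.
\end{lemma}

\begin{proof}
The union $H$ of the handles of index $0$ and $1$ is the product of a surface with $D$. After one negative stabilization, it carries a filling whose open book supports an overtwisted contact structure $\xi$. Make the attaching link $K\subset\partial H$ of the two-handles Legendrian in the complement of an overtwisted disc.

Legendrian stabilization changes the contact framing and the rotation number of a component by $(-1,\pm1)$. Connected sum with the boundary of an overtwisted disc changes them by $(1,\pm1)$. So we can arrange that each handle is attached with contact framing minus one, and we remain free to change each rotation number by any even integer.

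The almost complex structure then extends over the handles, and its relative Chern number on each handle is the rotation number \cite[Proposition 2.3]{Go}. The extensions of a spin$^c$ structure over a two-handle are classified by this relative Chern number, whose parity is fixed. Since $H$ has only one spin$^c$ structure, we can choose the rotation numbers so as to obtain $\fs$.

There is an open book supporting $\xi$ with $K$ on a page, such that the page framing is the contact framing and each component of $K$ is homologically nontrivial in the page. By Giroux's theorem \cite{Gi}, two open books supporting $\xi$ have a common positive stabilization. So we may assume that the open book of our filling on $H$ has these properties. The two-handles are now Lefschetz handles. The resulting open book on $\partial W$ supports the contact structure given by Legendrian surgery, whose spin$^c$ structure is $\fs|_{\partial W}$.
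\end{proof}

\subsection{Caps with many base points}

\begin{definition}
An achiral pencil $f$ on $C$ has a \textbf{hole} over $D$, with open book $(P,\phi)$, if the following hold.
\begin{enumerate}
\item The disc $D$ contains no critical value.
\item A union of components of $-\partial C$ is identified with the open book $P_\phi\cup(\partial P\times D)$, and $f$ restricts there to the standard map to $D$.
\item The fibers over the interior of $D$ are copies of a surface $G$ with $\partial G=\partial P$, the \textbf{inner fiber}. The fibers just outside $D$ are copies of the closed surface $F=G\cup P$.
\end{enumerate}
If this open book is all of $\partial C$, we call $f$ a \textbf{cap}. The cap is \textbf{good} if $P$ and $G$ are connected and all vanishing cycles are non-separating.
\end{definition}

Note that the inner fiber contains all the base points. As for fillings, $\fs_f$ restricts to the spin$^c$ structure of the open book.

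A good cap without base points and a filling with the same open book glue to an achiral Lefschetz fibration of a closed manifold over $\SSS^2$. All its vanishing cycles are non-separating. Indeed, since $G$ is connected, a curve in $P$ that separates $F$ bounds a subsurface of $P$.

Let $E_{g,e}$ be the disc bundle with Euler number $e$ over a closed oriented surface $\Sigma$ of genus $g$.

\begin{proposition}\label{model}
For $|e|\geq2$ there is an open book $\cO_{g,e}$ on $-\partial E_{g,e}$ with the following properties.
\begin{enumerate}
\item For every large $k$, the manifold $E_{g,e}$ carries a good cap with open book $\cO_{g,e}$ and fiber class $k[\Sigma]$. It has $k^2|e|$ base points, all of the sign of $e$.
\item The structure $\fs(\cO_{g,e})$ extends to a spin$^c$ structure on $E_{g,e}$ with
$$\langle c_1,\Sigma\rangle=\begin{cases}2-2g+e&\text{if }e>0,\\ 2-2g+3e&\text{if }e<0.\end{cases}$$
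\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $e>0$. Choose a complex structure on $\Sigma$ and a hermitian holomorphic line bundle $p:L\to\Sigma$ with a holomorphic section $\sigma$ having $e$ simple zeros. Let $z$ be the tautological section of $p^*L$ on the total space of $L$. The function $w=\sigma/z$ is a submersion on $\{z\neq0\}$. It defines a cap, with $e$ base points, on the disc bundle
$$C=\bigl\{\,|z|\le\max(1,|\sigma|/\delta)\,\bigr\}.$$
Let $\cO_{g,e}$ be its open book. The binding lies over the zeros of $\sigma$ and the pages are the level sets of $\arg w$, so up to radial rescaling $\cO_{g,e}$ does not depend on $\delta$. Its spin$^c$ structure is induced by the complex structure of $L$, which gives (2).

To raise the degree we modify $w$ inside $\{|z|<1\}$ only. For large $k$ the space
$$\mathcal V=\bigoplus_{j=0}^k H^0(\Sigma,L^j)\,z^{k-j}$$
of sections of $p^*L^k$ embeds the total space of $L$ in projective space. By Bertini's theorem a generic pair $(A_0,A_1)\in\mathcal V^2$ defines a pencil with transverse base points and nondegenerate critical points.

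Choose $\rho\in H^0(\Sigma,L^k)$ with simple zeros, distinct from those of $\sigma$. Fix a small $\varepsilon>0$, and take a generic pair very close to
$$(z^k,\ z^{k-1}\sigma+\varepsilon\rho).$$
On the shell $\{1/2\le|z|\le1\}$ the section $A_0$ does not vanish and $A_1/A_0$ is $C^1$-close to $w$. Interpolating with a cutoff function, we obtain a map $f$ which equals $A_1/A_0$ on $\{|z|\le1/2\}$, equals $w$ near $\{|z|\geq1\}$, and is a submersion on the shell. A small perturbation near the critical points separates their values.

The fiber over $\infty$ is the closed curve $\{A_0=0\}$, whose class is $k[\Sigma]$. It contains $k^2e$ zeros of $A_1$, and these are the base points.

Next, $G=\overline{f^{-1}(0)}\cap\{|z|\le1\}$ is smooth and connected. Indeed, the curve
$$\{z^{k-1}\sigma+\varepsilon\rho=0,\ |z|\le1/2\}$$
is a smooth cyclic cover of $\Sigma$ minus $e$ small discs, totally ramified over the zeros of $\rho$. The surface $G$ is a small perturbation of this curve, extended by $e$ annuli in the shell. After shrinking $\delta$, the map $f$ is therefore a cap with open book $\cO_{g,e}$ and connected inner fiber.

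A separating vanishing cycle would split a singular fiber into two closed surfaces with intersection number $\pm1$. This is impossible, since all intersection numbers in $E_{g,e}$ are multiples of $e$. So the cap is good.

For negative Euler number, keep the same maps and reverse the orientations of the total space and of $\Sigma$. This gives (1). For (2), let $v$ be the Euler class of $\ker dw$ and let $u$ be the pullback by $w$ of the generator of $H^2(\SSS^2)$. Before the reversal, $c_1=v+2u$ and $\langle u,\Sigma\rangle=|e|$, so $\langle v,\Sigma\rangle=2-2g-|e|$. After the reversal the Chern number is $\langle -v+2u,-\Sigma\rangle=2-2g-3|e|$.
\end{proof}

\subsection{Trading base points for stabilizations}

We use two operations on achiral pencils.

\smallskip
\emph{Joining base points.} Let $p$ be a positive base point and $q$ a negative one. Remove a small round ball from the chart around each, and glue collars of the two boundary spheres by an inversion $z\mapsto\epsilon z/|z|^2$. The inversion preserves $[z_1:z_2]$ and reverses the orientation of $\CC^2$. So the result is an oriented manifold with an achiral pencil, in which $p$ and $q$ have been replaced by a neck $\SSS^3\times I$. In each fiber, two discs have been replaced by an annulus.

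\smallskip
\emph{Widening a hole.} Let $\zeta$ be a properly embedded arc in the inner fiber $G$ which avoids the base points, and let $h\subset G$ be a thin band around it. Trivialize the fibration over $D$ near $\zeta$, extending the given trivialization of $\partial P\times D$, and remove $h\times D$. This drills the arc $\zeta$ out of the manifold. The new hole has open book $(P\cup h,\phi\cup\mathrm{id})$, and its inner fiber is $G$ cut along $\zeta$.

\smallskip
For non-orientable manifolds we need an equivariant notion of cap. Let $r(w)=1/\bar w$ be the reflection of $\SSS^2$ in the equator.

\begin{definition}
Let $C$ be a compact four-manifold with orientation cover $\hat C$ and deck involution $\iota$. A \textbf{symmetric cap} on $C$ is an achiral pencil $f$ on $\hat C$ with $f\circ\iota=r\circ f$, such that $\partial\hat C$ consists of a hole over $D$ and of its image under $\iota$. The hole over $D$ defines an open book on $\partial C$. The cap is \textbf{good} if the page and the inner fiber of this hole are connected and all vanishing cycles are non-separating.
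\end{definition}

The involution preserves the orientation of the fibers, and it exchanges positive and negative base points and critical points. Both operations above can be performed on a symmetric cap, together with their images under $\iota$. For joining we require $q\neq\iota p$.

\begin{proposition}\label{trade}
Let $C$ carry a good cap with open book $\cO$ and with base points of both signs. Let $\cO'$ be any stabilization of $\cO$. Then $C$ carries a good cap with open book $\cO'$, with the same fiber class, and with one base point fewer of each sign.

The same holds for a good symmetric cap with at least two $\iota$-orbits of base points. In that case the number of orbits decreases by two.
\end{proposition}

\begin{proof}
Let $\cO'$ be the stabilization along $\gamma\subset P$, and let $p$ and $q$ be base points of opposite signs. Since $G$ is connected, there are disjoint arcs $\zeta_p,\zeta_q\subset G$ from the two ends of $\gamma$ to $p$ and to $q$, avoiding the other base points.

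Join $p$ and $q$. The two arcs connect through the new annulus to form a properly embedded arc $\zeta$ in the inner fiber, which crosses the neck once. Widen the hole along $\zeta$, and call the resulting manifold $C^\circ$. Its open book is $(P\cup h,\phi\cup\mathrm{id})$. Its inner fiber is obtained from $G$ by making two slits and attaching a strip, so it is connected.

We now identify $C^\circ$. Let $C_1$ be the result of removing from $C$ the balls around $p$ and $q$ together with tubes around $\zeta_p$ and $\zeta_q$. Each ball with its tube is a four-ball meeting $\partial C$ in a three-ball around an end of $\gamma$. Hence $C_1$ is diffeomorphic to $C$, by a diffeomorphism supported near these two four-balls. What is left of the neck is
$$(\SSS^3\setminus\text{open ball})\times I= D^3\times I .$$
Thus $C^\circ$ is $C$ with a one-handle attached at the ends of $\gamma$.

The belt sphere of this handle meets each page in a cocore of the band $h$. The curve $c$, formed by $\gamma$ and the core of $h$, therefore meets the belt sphere transversally in one point.

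Attach a Lefschetz two-handle to $C^\circ$ along $c$. In terms of the map, choose a smaller disc $D'\subset D$, and fill the hole over $D\setminus D'$ by a fibration with fiber $P\cup h$ and one critical point, with vanishing cycle $c$. The result is a cap with open book $(P\cup h,\phi\circ\tau_c^{\pm1})$. Either sign can be obtained by choosing the sign of the critical point.

The two-handle cancels the one-handle. So the new manifold is diffeomorphic to $C$, by a diffeomorphism which on the boundary is the identity outside a ball around $\gamma$. It carries the new open book to $\cO'$.

The curve $c$ is nonzero in $H_1(P\cup h)$ and the inner fiber is connected, so $c$ is non-separating. The old vanishing cycles remain non-separating. A closed fiber has been modified only inside the two balls and the one-handle, so its homology class is unchanged.

In the symmetric case, choose $p$ and $q$ in different orbits and perform each step together with its image under $\iota$. Since $D$ and $r(D)$ are disjoint, the arcs project to disjoint embedded arcs in $C$. The effect on $C$ is again the addition of a cancelling pair of handles. The second neck only adds a handle to the inner fiber.
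\end{proof}

\begin{corollary}\label{glue}
Suppose that $X=C\cup W$, where $W$ is a two-handlebody. Let $\cO$ be an open book on $\partial W$ such that $\fs(\cO)$ extends over $W$. Then there is an integer $N$, depending only on $W$ and $\cO$, with the following properties.
\begin{enumerate}
\item If $C$ carries a good cap with open book $\cO$ and with $n\geq N$ base points of each sign, then $X$ is an achiral Lefschetz fibration over $\SSS^2$.
\item If $C$ carries a good symmetric cap with open book $\cO$ and with $2n\geq2N$ orbits of base points, then the orientation cover of $X$ has an achiral Lefschetz fibration $f$ over $\SSS^2$ with $f\circ\iota=r\circ f$.
\end{enumerate}
In both cases the fiber is connected, its class is that of the cap, and the vanishing cycles are non-separating.
\end{corollary}

\begin{proof}
By Lemma \ref{harer} and Theorem \ref{GG}, some open book obtained from $\cO$ by finitely many stabilizations bounds a filling on $W$. Let $N$ be the number of these stabilizations. Stabilize $n-N$ more times in any way, so that the result still bounds a filling on $W$. Applying Proposition \ref{trade} $n$ times gives a good cap on $C$ with this open book and no base points. Glue in the filling, and in case (2) its image under $\iota$ as well.
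\end{proof}

\section{The case with vanishing obstructions}

To apply Corollary \ref{glue} we need the complement of the cap to be a two-handlebody. As in \cite{GK}, we achieve this by adding tubes to a surface. We write $\nu$ for a closed tubular neighbourhood and $\natural$ for boundary connected sum, which inside $X$ is taken along an arc.

\begin{lemma}\label{tubes}
Let $\Sigma\subset X$ be a closed connected oriented surface and let $A\subset X\setminus\nu\Sigma$ be a compact domain with connected boundary. Suppose that $X\setminus A$ is connected and oriented. For every large $g$, we can add tubes to $\Sigma$ in $X\setminus A$ so that it has genus $g$ and the complement of $\nu\Sigma\,\natural\,A$ is a two-handlebody.
\end{lemma}

\begin{proof}
The complement of $\nu\Sigma\,\natural\,A$ is connected with connected boundary, so it has a handle decomposition without four-handles. By adding cancelling pairs of two- and three-handles, we can make the number of three-handles any large integer. Their cocores are arcs, and removing these leaves a two-handlebody $W_0$.

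Slide the ends of the arcs to $\partial\nu\Sigma$ and extend them radially to $\Sigma$. Thicken the arcs to solid cylinders $D^2\times I$ with end discs in $\Sigma$, compatibly with the orientation of $\Sigma$. Let $\Sigma'$ be the surface obtained by tubing along them.

The union of $\Sigma$ and the solid cylinders collapses onto the union of $\Sigma$ and the arcs. It also collapses onto the union of $\Sigma'$ and the middle discs $D^2\times\{1/2\}$. So its regular neighbourhood is $\nu\Sigma'$ with two-handles attached. Dually, the complement of $\nu\Sigma'\,\natural\,A$ is $W_0$ with two-handles attached.
\end{proof}

\subsection{Orientable manifolds: a topological result}\label{oriented}

\begin{theorem}\label{thm:oriented}
Let $X$ be a closed connected oriented four-manifold and let $b\in H_2(X;\ZZ)$ be a non-torsion class with $b\cdot b=0$. For every large $k$ there is an achiral Lefschetz fibration $X\to\SSS^2$ with connected fiber in the class $2kb$ and with non-separating vanishing cycles.
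\end{theorem}

\begin{proof}
Choose a class $y$ with $d=y\cdot b>0$, and put
$$y'=2d\,y-(y\cdot y)\,b,\qquad x_\pm=b\pm y',\qquad e=4d^2.$$
Then $y'\cdot y'=0$, and therefore
$$x_+\cdot x_-=0,\qquad x_\pm\cdot x_\pm=\pm e,\qquad x_++x_-=2b.$$
Represent $x_\pm$ by connected embedded surfaces $\Sigma_\pm$. We make them disjoint by tubing $\Sigma_+$ along arcs of $\Sigma_-$ that join intersection points of opposite signs.

By Lemma \ref{tubes} we may assume that the complement $W$ of $C=\nu\Sigma_+\,\natural\,\nu\Sigma_-$ is a two-handlebody. The proof of that lemma shows that we can then increase either of the genera $g_\pm$ by any amount and keep this property.

Take a spin$^c$ structure on $X$ and twist it by a large negative multiple of the class dual to $x_+-x_-$. This gives a structure $\fs$ for which both numbers $\langle c_1(\fs),x_\pm\rangle$ are very negative. They have the parity of $e$. So we can increase the genera until
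$$\langle c_1(\fs),x_+\rangle=2-2g_++e,\qquad \langle c_1(\fs),x_-\rangle=2-2g_--3e.$$
A spin$^c$ structure on a disc bundle over a closed oriented surface is determined by this number. By Proposition \ref{model}(2), the open book
$$\cO=\cO_{g_+,e}\,\#\,\cO_{g_-,-e}$$
satisfies $\fs(\cO)=\fs|_{\partial W}$. The manifold $W$ and the open book $\cO$ are now fixed, and with them the integer $N$ of Corollary \ref{glue}.

For large $k$, take the caps of Proposition \ref{model} on $E_{g_+,e}$ and $E_{g_-,-e}$, with distinct critical values. Joining a base point of the first to a base point of the second gives a cap on the connected sum. Widen its hole along an arc that runs from the first page to the second, crossing the neck once.

Drilling out this arc turns the connected sum into the boundary connected sum $C$, and the open book becomes $\cO$. The inner fiber stays connected, because the arc joins different boundary components. We have obtained a good cap on $C$ with fiber class $k(x_++x_-)=2kb$ and with $k^2e-1$ base points of each sign. As soon as $k^2e-1\geq N$, Corollary \ref{glue} applies.
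\end{proof}

\begin{remark}
The hypothesis cannot be weakened, since the fiber of a fibration over $\SSS^2$ has square zero. Our method gives only large even multiples of $b$. We do not know whether $b$ itself is always a fiber class.
\end{remark}

\subsection{Non-orientable manifolds: a topological result}\label{nonorientable}

In the non-orientable case one surface is enough, because its two lifts to the orientation cover have opposite self-intersections. The cap must also contain a hypersurface dual to $w_1(X)$, so that its complement is orientable. We construct such caps first.

Let $Y$ be a closed connected oriented three-manifold with a connected double cover $\hat Y$. Let $T=(\hat Y\times[-1,1])/\ZZ_2$ be the associated twisted interval bundle, whose boundary is $\hat Y$. Let $(Q,\psi)$ be an open book on $Y$ with connected binding, and put $m=b_1(Q)$. The binding is null-homologous, so the cover is trivial over it, and the open book lifts to an open book $(\hat Q,\hat\psi)$ on $\hat Y$. The surface $\hat Q$ is connected because $\pi_1(Q)\to\pi_1(Y)$ is onto.

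\begin{proposition}\label{symmetric}
Let $e\geq2$. For every large $k$, the manifold $E_{g,e}\,\natural\,T$ carries a good symmetric cap with open book $\cO_{g,e}\,\#\,(\hat Q,\hat\psi)$ and with $k^2e-2m$ orbits of base points. Its fiber class projects to $2k[\Sigma]$.
\end{proposition}

\begin{proof}
Write $Q$ as a disc with $m$ bands. We may assume that the double cover is nontrivial along every band. Indeed, it is nontrivial along some band. If it is trivial along another, then two bands of different types have adjacent feet, and we slide the trivial one over the nontrivial one.

Take the cap of Proposition \ref{model} on $E=E_{g,e}$ and extend it to $E\sqcup\iota E$ by the rule $f\circ\iota=r\circ f$. After moving the critical values slightly and shrinking $D$, this is a symmetric cap on $E$ with no critical value on the equator. Let $D_0$ be an $r$-invariant disc which contains $D$ and $r(D)$ in its interior and contains no critical value. By transport over $D_0$, we view the inner fiber $G$ of $E$ as a subsurface of a fiber over the equator.

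\smallskip
\emph{Step 1: embedding $\hat Q$ in a fiber.} Choose an embedded star in the interior of $G$ whose $2m$ legs end at base points and which avoids the other base points. Label the ends $p_1,q_1,\dots,p_m,q_m$ according to the cyclic order of the feet of the bands of $Q$. Join $p_i$ to $\iota q_i$, and $\iota p_i$ to $q_i$, for every $i$.

The star and its image under $\iota$ connect through the necks to form an invariant graph. A neighbourhood of this graph in the fiber is a copy of $\hat Q$, on which $\iota$ acts as the deck transformation. Transport over $D_0$ gives an embedded product $\hat Q\times D_0$, disjoint from the boundary and from the remaining base points, on which the involution is $(\iota,r)$. Let $H$ be its quotient.

Downstairs, $E$ has been replaced by its connected sum with $m$ non-orientable $\SSS^3$-bundles over $\SSS^1$, and $H$ is a regular neighbourhood of the standard wedge of $m$ circles. The sum of these $m$ bundles is the double of $H$. So the new manifold is $E\,\#\,M$, where
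$$M=\bigl((\hat Q\times\SSS^2)\cup(\partial\hat Q\times D^3)\bigr)\big/(\iota,r)$$
and the sphere $\SSS^2=\partial D^3$ here is the double of $D_0$. The connected sum is taken away from $H$.

\smallskip
\emph{Step 2: inserting the monodromy.} Remove $\hat Q\times D$ and $\hat Q\times r(D)$. Let $J\subset D_0$ be an $r$-invariant segment from $\partial D$ to $\partial r(D)$. Cut along $\hat Q\times J$ and reglue by $\hat\psi$. Since $\hat\psi$ commutes with $\iota$ and is the identity near $\partial\hat Q$, the result is again a symmetric cap. With the appropriate direction of regluing, its open book is the disjoint union of $\cO_{g,e}$ and $(\hat Q,\hat\psi)$.

The complement of $D\cup r(D)$ in the double of $D_0$ is an annulus $\SSS^1\times[-1,1]$. So the double cover of $M$ has become
$$\bigl(\hat Q_{\hat\psi}\times[-1,1]\bigr)\cup\bigl(\partial\hat Q\times D^2\times[-1,1]\bigr)=\hat Y\times[-1,1].$$
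The involution acts by the deck transformation on $\hat Y$ and by reflection on the interval. Thus the manifold is now $E\,\#\,T$.

The inner fiber consists of $G$ minus a disc around the star, of a closed fiber of $\iota E$ minus a disc, and of $2m$ strips joining these two pieces. It is connected.

\smallskip
\emph{Step 3: connecting the boundary.} Widen the hole along an arc in $G$ that runs from $\partial G$ to the disc around the star. This arc joins the two boundary components of $E\,\#\,T$ and crosses the connected sum sphere once. The manifold becomes $E\,\natural\,T$ and the open book becomes the connected sum. The inner fiber stays connected, and no critical points have been added, so the cap is good.

Finally, a fiber over a point outside $D_0$ is obtained by adding tubes to a fiber of $E$ and a fiber of $\iota E$. Its class therefore projects to $2k[\Sigma]$.
\end{proof}

\begin{theorem}\label{thm:nonorientable}
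Let $X$ be a closed connected non-orientable four-manifold such that $b_2(X)>0$ and $w_2(X)$ has an integral lift. Then its orientation cover has an achiral Lefschetz fibration $f:\hat X\to\SSS^2$ with $f\circ\iota=r\circ f$. The fiber is connected, its class projects to a nonzero element of $H_2(X;\RR)$, and the vanishing cycles are non-separating.
\end{theorem}

\begin{proof}
\emph{The surface.} The cover $\hat X$ has signature zero and $b_2>0$, so it has a class $x$ with $x\cdot x>0$. Since $\iota$ reverses the orientation, $x\cdot\iota x=0$. Hence $(x+\iota x)\cdot x>0$, and $x$ projects to a nonzero class in $H_2(X;\RR)$.

Represent $x$ by a connected surface transverse to its image under $\iota$. Take two parallel copies and resolve their intersections. This gives a connected surface $S$ in the class $2x$ such that $S\cap\iota S$ consists of an even number of $\iota$-orbits.

The two points of an orbit have opposite intersection signs. Given two orbits, join the positive point of one to the negative point of the other by an arc in $\iota S$ avoiding the other intersection points. Tube $S$ along this arc, and modify $\iota S$ accordingly. This removes both orbits. So we may assume that $S\cap\iota S=\emptyset$. Then $S$ projects to an embedded surface $\Sigma\subset X$ with orientable neighbourhood. Its self-intersection is $e=4\,x\cdot x$, and it is nonzero in $H_2(X;\RR)$.

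\smallskip
\emph{The hypersurface.} Let $\ell=\Lambda^4TX$, and let $Y$ be the zero set of a generic section of $\ell$ that does not vanish on $\nu\Sigma$. Then $Y$ is dual to $w_1(X)$, and tubing along arcs preserves this property. So we may assume that $Y$ is connected. If it is two-sided, then it is non-separating, and tubing along an arc from one side to the other makes it one-sided. All these arcs can be chosen to avoid $\nu\Sigma$.

The normal bundle of $Y$ is $\ell|_Y$. Thus $Y$ is orientable, $T=\nu Y$ is a twisted interval bundle with connected boundary $\hat Y$, and the complement $X'$ of $T$ is connected and orientable. Orient $X'$ so that $\Sigma\cdot\Sigma=e$, and orient $Y$ compatibly with $\hat Y=\partial X'$. By Lemma \ref{tubes} we may assume that the complement $W$ of $C=\nu\Sigma\,\natural\,T$ is a two-handlebody. We may still increase the genus $g$ of $\Sigma$.

\smallskip
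\emph{The open book.} The stable bundle $TX-\ell$ is oriented, and its second Stiefel--Whitney class is $w_2(X)$. So it has a spin$^c$ structure $\fs$. This bundle restricts stably to $TX'$ on $X'$ and to $TY$ on $Y$. Hence $\fs$ induces spin$^c$ structures on $X'$ and on $Y$, and on $\hat Y$ the first restricts to the pullback of the second.

Since $[\Sigma]\neq0$ in $H_2(X;\RR)$, we can twist $\fs$ to make $\langle c_1(\fs),\Sigma\rangle$ very negative. Then we increase $g$ until this number equals $2-2g+e$.

Every plane field on $Y$ is homotopic to a contact structure, and every contact structure is supported by an open book with connected binding \cite{Gi,E}. So $Y$ has an open book $(Q,\psi)$ with connected binding whose spin$^c$ structure is the one induced by $\fs$. The open book $\cO=\cO_{g,e}\,\#\,(\hat Q,\hat\psi)$ then satisfies $\fs(\cO)=\fs|_{\partial W}$.

All these choices are independent of $k$. The number $k^2e-2m$ is even and tends to infinity with $k$. The theorem follows from Proposition \ref{symmetric} and Corollary \ref{glue}.
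\end{proof}

\subsection{Vanishing obstructions: a Poisson result}\label{poisson}

It remains to pass from fibrations to Poisson structures. This is the construction of Thurston and Gompf, as adapted in \cite{C,CK}. We recall it in order to keep track of the cohomology class and of the involution.

\begin{proposition}\label{form}
Let $f$ be a fibration as in Theorem \ref{thm:oriented} or Theorem \ref{thm:nonorientable}, and let $a\in H^2(X;\RR)$ be nonzero on the fiber. Then $X$ has a $b$-symplectic form of class $a$ with nonempty critical hypersurface $Z$. In the orientable case $Z$ is the preimage of a circle, and its symplectic leaves are fibers of $f$.
\end{proposition}

\begin{proof}
Since we may change the sign of the form at the end, we assume that $a$ is positive on the fiber. Suppose first that $X$ is oriented.

Near each critical point choose charts in which $f=z_1z_2$ and the fibers have their complex orientation. This is possible for either sign, after conjugating both charts if necessary. The chart on $\SSS^2$ then preserves the orientation exactly when the critical point is positive.

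Fix a closed form $\eta_0$ representing $a$. Since the vanishing cycles are non-separating, a small neighbourhood of any fiber has one-dimensional second cohomology. It carries a form $\eta_0+d\theta_i$ which is positive on the fibers and which, near a critical point, is a positive multiple of the standard K\"ahler form; see \cite[proof of Theorem 10.2.18]{GS}. Take a subordinate partition of unity $\rho_i$ on $\SSS^2$, constant near the critical values. The closed form
$$\eta=\eta_0+d\Bigl(\sum_i(\rho_i\circ f)\,\theta_i\Bigr)$$
represents $a$ and has the same two properties on all of $X$.

Choose a circle in $\SSS^2$ separating the positive critical values from the negative ones. Let $\Omega$ be a $b$-symplectic form on $\SSS^2$ with its pole along this circle, whose sign at each critical value is the sign of the critical point. By adding area on one side we make the class of $\Omega$ zero. Put
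$$\omega=\eta+Kf^*\Omega,\qquad K>0.$$
Near the critical points, $\omega$ tames the complex structure of the chart for every $K$. On the rest of $X$, which is compact, $\eta\wedge f^*\Omega$ is a nowhere vanishing top form on ${}^bTX$. So $\omega^2=\eta^2+2K\eta\wedge f^*\Omega$ does not vanish when $K$ is large. The class of $\omega$ is $a$. Its residue is pulled back from the circle, so the leaves in $Z$ are fibers.

In the non-orientable case we work on $\hat X$. Choose the charts equivariantly and average $\eta$ under $\iota$, which preserves the orientation of the fibers. There are no critical values on the equator, and $r$ exchanges positive and negative ones. Choose a circle in the open upper hemisphere enclosing exactly the negative critical values of that hemisphere. Take $\Omega$ with $r^*\Omega=\Omega$ and with the required signs, having poles along this circle, its mirror image and the equator. Its class is zero because $r$ reverses the orientation. Then $\omega$ is $\iota$-invariant and descends to $X$.
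\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a closed connected smooth four-manifold.
\begin{enumerate}
\item If $X$ is orientable, it is a Poisson $b$-manifold with nonempty critical hypersurface if and only if its intersection form is indefinite.
\item If $X$ is non-orientable, it is a Poisson $b$-manifold if and only if $b_2(X)>0$ and $w_2(X)$ has an integral lift.
\end{enumerate}

Furthermore, suppose that $X$ is oriented, and that $a\in H^2(X;\RR)$ and $b\in H_2(X;\ZZ)$ satisfy $b\cdot b=0$ and $\langle a,b\rangle\neq0$. Then $X$ has a $b$-symplectic form of class $a$ whose critical hypersurface is a connected symplectic mapping torus, with leaves representing a nonzero multiple of $b$.
\end{theorem}

\begin{proof}
A non-orientable manifold is not symplectic, so in (2) the critical hypersurface is automatically nonempty. The conditions are necessary by Propositions \ref{first} and \ref{second}.

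The last assertion follows from Theorem \ref{thm:oriented} and Proposition \ref{form}. It implies sufficiency in (1), because an indefinite unimodular lattice contains a nonzero vector of square zero \cite[Chapter V]{Se}. Sufficiency in (2) follows from Theorem \ref{thm:nonorientable} and Proposition \ref{form}.
\end{proof}

\begin{corollary}
Whether a closed smooth four-manifold is a Poisson $b$-manifold with nonempty critical hypersurface depends only on its homotopy type.
\end{corollary}

\begin{example}
The manifold $K3\#K3$ has no symplectic structure, but it is a Poisson $b$-manifold with each of its smooth structures. A closed orientable hyperbolic four-manifold has signature zero, so it is a Poisson $b$-manifold if and only if $b_2>0$.
\end{example}

\begin{example}
The manifold $\RP^4$ is not a Poisson $b$-manifold, since $b_2=0$. As $w_2(\RP^4)=0$, the sum $\RP^4\#\CP^2$ is one. On the other hand $Sq^1w_2\neq0$ on $\RP^2\times\RP^2$, so no closed manifold having it as a connected summand is a Poisson $b$-manifold.
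\end{example}

\end{document}
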